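\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\fp}{\operatorname{fp}}
\begin{document}

\title{A short proof that powers have bounded width in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nikolov and Segal showed that the word $x^{q}$ has bounded width in
$d$-generator finite groups. We give a short proof, in which one character
estimate replaces their analysis of equations in soluble and semisimple
groups. 20E18, 20C15, 20P05.
\end{abstract}

\section{Introduction}

\subsection{The main result}

If $X$ is a subset of a group, $X^{\ast n}$ denotes the set of products of $n$
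elements of $X$. Given a group $H$, put $H_{q}=\{h^{q}\mid h\in H\}$ and
$H^{q}=\langle H_{q}\rangle$. This note gives a new proof of the following
theorem of Nikolov and Segal \cite{NSP}.

\begin{theorem}
\label{main}For all $d,q\in\mathbb{N}$ there is a number $f=f(d,q)$ such that
$H^{q}=H_{q}^{\ast f}$ for every $d$-generator finite group $H$.
\end{theorem}

The usual consequence for profinite groups follows.

\begin{corollary}
In a finitely generated profinite group $G$, every subgroup $G^{q}$ is open,
and hence so is every subgroup of finite index.
\end{corollary}

Indeed, the compact subset $G_{q}^{\ast f}$ of $G^{q}$ has the same image as
$G^{q}$ in each continuous finite quotient, so the two are equal and $G^{q}$
is closed. Its index is finite by the solution of the Restricted Burnside
Problem.

We deduce Theorem \ref{main} from a statement about conjugacy classes, which
uses a notion from \cite{NS1}. Throughout, `simple' means non-abelian simple.

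\medskip

\noindent\textbf{Definition.} A normal subgroup $K$ of a finite group $G$ is
\emph{acceptable} if $K=[K,G]$ and no chief factor of $G$ inside $K$ is
isomorphic to $S$ or $S\times S$ with $S$ simple.

\begin{theorem}
\label{conj}Let $K$ be an acceptable normal subgroup of a $d$-generator finite
group $G$, and suppose that $G=K\langle y_{1},\ldots,y_{r}\rangle$. Then each
element of $K$ is a product of $O(dr^{2})$ conjugates of the elements
$y_{i}^{\pm1}$, the implied constant being absolute.
\end{theorem}

\subsection{Earlier work}

The proof of Theorem \ref{main} in \cite{NSP} rests on the two long papers
\cite{NS1} and \cite{NS2}. Nikolov and Segal later gave a more streamlined
proof in \cite{NS3}, the simplest that we know of. It passes through general
commutator theorems, one of which (\cite{NS3}, Theorem 1.3) gives Theorem
\ref{conj} with a different bound. So it is the proof of Theorem \ref{conj}
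that is new here, not its qualitative content. We use no result from these
four papers, and we do not recover their commutator theorems in full
generality.

All these proofs, ours included, follow the plan of Segal \cite{S} for soluble
groups: solve an equation modulo a small normal subgroup $N$, and lift the
solution in such a way that certain elements continue to generate the group.
The hard part has been to lift the equation. In \cite{NS1} and \cite{NS2} this
takes a study of quadratic maps when $N$ is soluble. When $N$ is not soluble
it takes long combinatorial reductions, followed by theorems on twisted
commutators in quasisimple groups. In \cite{NS3} the results on quasisimple
groups are obtained more easily by the `Gowers trick', but the combinatorial
reductions remain.

We replace this material by Proposition \ref{equi}. Take elements that
generate $G$ modulo $N$, conjugate them at random by $N$, and multiply. In the
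Fourier expansion of the resulting distribution only the $G$-\emph{invariant}
characters of $N$ survive. There are few of these, and their contributions are
easy to estimate, whether or not $N$ is soluble. As a result, more than half of
a coset of $N$ consists of products of generating tuples. Two such tuples then
solve the equation, by the pigeonhole principle.

The other ingredients are adaptations of known ones. The choice of $N$ and the
count of non-generating tuples come from \cite{S} and \cite{NS1}, and the
reduction of that count to almost simple groups is in the manner of \cite{MS}.
Lemma \ref{fix} is a version of the fixed-point theorem in \cite{NS3}, \S 2.1.
Its use of four conjugates is taken from there, and goes back in part to
\cite{GSS}. The series of subgroups in \S \ref{powers} is modelled on
\cite{NS1}, \S \S 2--3. The Fourier calculation is a coset form of the
classical formula of Frobenius, and controlling such formulae by sums of
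negative powers of character degrees is the method of Liebeck and Shalev
\cite{LS2}.

\section{Preliminary results}

From now on groups are finite. We write $x^{y}=y^{-1}xy$ and $[x,y]=x^{-1}x^{y}$,
and $[G,y]$ is the \emph{set} of commutators $[g,y]$ with $g\in G$. Apart from
textbook group theory and character theory, we quote five results. All of them
depend on the classification of finite simple groups, and all but the first
concern a single simple or almost simple group.

\begin{enumerate}
\item[(A)] A $d$-generator finite group of exponent dividing $q$ has order at
most some number $\beta(d,q)$ (the Restricted Burnside Problem, \cite{Z1},
\cite{Z2}).

\item[(B)] A simple group is generated by two elements \cite{AG}. Its outer
automorphism group is soluble, and its Schur multiplier is generated by two
elements \cite{GLS}.

\item[(C)] There is a number $\mu=\mu(q)$ such that $S=S_{q}^{\ast\mu}$ for
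every simple group $S$ with $S^{q}\neq1$ (\cite{MZ}, \cite{SW}).

\item[(D)] There is an absolute constant $c_{0}$ such that
$\sum_{\xi\in\Irr(S)}\xi(1)^{-2}\leq c_{0}$ for every simple group $S$
(\cite{LS2}, Theorem 1.1).

\item[(E)] There is an absolute constant $c\in\mathbb{N}$ such that, for each
$t$, an almost simple group has at most $t^{c}$ maximal subgroups of index $t$
not containing its socle (\cite{MS}, \cite{LS1}).
\end{enumerate}

We need (D) for quasisimple groups, where it follows quickly from the simple
case.

\begin{lemma}
\label{zeta}There is an absolute integer constant $s\geq2$ such that
\[
\sum_{1\neq\phi\in\Irr(Q)}\phi(1)^{-s}\leq\frac{1}{2}
\]
for every quasisimple group $Q$.
\end{lemma}

\begin{proof}
Put $S=Q/\mathrm{Z}(Q)$ and consider the irreducible characters of $Q$ of a
given degree $e\geq2$. Since $Q$ is perfect, taking determinants shows that
their central characters $\lambda$ satisfy $\lambda^{e}=1$. By (B) there are
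at most $e^{2}$ such $\lambda$. If $\phi$ and $\psi$ have degree $e$ and the
same central character, then $\phi\overline{\psi}$ is a character of $S$. So
$\phi$ is a constituent of $\xi\psi$ for some $\xi\in\Irr(S)$ with
$\xi(1)\leq e^{2}$. By (D) there are at most $c_{0}e^{4}$ such $\xi$, and each
$\xi\psi$ has at most $e^{2}$ constituents of degree $e$. Thus $Q$ has at most
$c_{0}e^{8}$ irreducible characters of degree $e$, and any large $s$ will do.
\end{proof}

Call $N\vartriangleleft G$ \emph{quasi-minimal} if it is minimal subject to
$1\neq N=[N,G]$. Every non-trivial acceptable subgroup contains such an $N$.
We always write $Z$ for the intersection of $N$ with the hypercentre of $G$.

\begin{lemma}
\label{qm}Let $N$ be a quasi-minimal normal subgroup of $G$.

\emph{(i)} $N/Z$ is a non-central chief factor of $G$, and $Z$ contains every
normal subgroup of $G$ that is properly contained in $N$.

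\emph{(ii)} $Z\leq\mathrm{Z}(N)$, and no proper subgroup $L$ of $G$ satisfies
$LZ=G$.

\emph{(iii)} If $N/Z$ is a product of $n$ simple groups, then $N$ is a central
product of $n$ quasisimple groups, which $G$ permutes transitively.
\end{lemma}

\begin{proof}
If $M<N$ is normal in $G$, the series $M,[M,G],[M,G,G],\ldots$ reaches $1$ by
minimality, so $M\leq Z$. As $N=[N,G]\neq1$, we have $Z\neq N$ and $N/Z$ is
non-central. This proves (i). Say $Z\leq\mathrm{Z}_{i}(G)$. Then $N$ lies in
$\gamma_{i+1}(G)$, which centralizes $Z$. If $LZ=G$ then
$\gamma_{i+1}(L)=\gamma_{i+1}(G)\geq Z$, so $L=G$. This proves (ii). In (iii),
$N$ is perfect by (i), and a perfect central extension of a product of simple
groups has the stated form.
\end{proof}

The last two lemmas are well known. The first is a weak form of a result of
Hamidoune, and the second is due to Stroud.

\begin{lemma}
\label{dense}If $G=\langle X\rangle$, where $1\in X=X^{-1}$ and
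$|G|\leq b|X|$ with $b\in\mathbb{N}$, then $G=X^{\ast3b}$.
\end{lemma}

\begin{proof}
Otherwise there are elements $g_{i}$ of word length exactly $3i$ for
$0\leq i\leq b$, and the $b+1$ sets $g_{i}X$ are disjoint.
\end{proof}

\begin{lemma}
\label{nilp}If $G=\langle y_{1},\ldots,y_{r}\rangle$ is nilpotent, then
$G^{\prime}=[G,y_{1}]\cdots[G,y_{r}]$.
\end{lemma}

\begin{proof}
Use induction on the class $k\geq2$. By bilinearity, each element of the
central subgroup $\gamma_{k}(G)$ has the form $\prod_{i}[b_{i},y_{i}]$ with
$b_{i}\in\gamma_{k-1}(G)$. Moreover
$[a_{i},y_{i}][b_{i},y_{i}]=[a_{i}b_{i},y_{i}]$ for all $a_{i}\in G$.
\end{proof}

\section{Generators}

In this section and the next, $G=\langle g_{1},\ldots,g_{d}\rangle$, the
normal subgroup $K$ is acceptable, and $G=K\langle Y\rangle$ where
$Y=\{y_{1},\ldots,y_{r}\}$. Repeats are allowed, so we may take $r\geq4$.
These hypotheses pass to every quotient of $G$.

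They also imply that $Y$ generates $G$ as a normal subgroup. For if $M$ were a
maximal normal subgroup containing $Y$, then $G/M=KM/M$ would be acceptable in
itself, so it could be neither abelian nor simple.

\begin{lemma}
\label{fix}\emph{(i)} If $G$ acts transitively on $n>1$ points, then some
$y\in Y$ moves at least $n/r$ of them, and so has at most $n(1-1/(2r))$ cycles.

\emph{(ii)} If $V$ is a non-trivial irreducible $\mathbb{F}_{p}G$-module, then
some $y\in Y$ satisfies $|\mathrm{C}_{V}(y)|\leq|V|^{1-1/(2r)}$.
\end{lemma}

\begin{proof}
In (i) we may pass to a system of maximal blocks, and so assume that the
action is primitive. In both parts we may assume that it is faithful. We claim
that there are subgroups $1\neq T\vartriangleleft N\vartriangleleft G$ such
that $T$ lies in a subgroup $R$ generated by $r$ conjugates of elements of $Y$.

If $K=1$, take $T=N=R=G$. Otherwise let $N\leq K$ be quasi-minimal. We shall
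take
\[
R=\langle y,y^{a},y^{b},y^{ab}\rangle
\]
for suitable $y\in Y$ and $a,b\in N$. This group contains $[a,y]$, $[b,y]$ and
$[[a,y],b]$.

Suppose that $N/Z$ is abelian. As $Y$ normally generates $G$, we can choose
$y$ and $a$ with $[a,y]\neq1$. Then either $[a,y]$ or some $[[a,y],b]$ is a
non-trivial element of $\mathrm{Z}(N)$, and we let it generate $T$.

Suppose instead that $N$ is a central product of quasisimple groups. There are
at least three of them, so some $y\in Y$ moves one of them, say $T$. By (B) we
have $T=\langle a,b\rangle$ for some $a,b$. Since $T^{y}$ centralizes $T$, the
group $R\cap T$ contains $[[a,y],b]=[a^{-1},b]$, which is not central in $T$.
Also $[a,y]$ and $[b,y]$ act on $T$ as $a^{-1}$ and $b^{-1}$, so
$R\cap T\vartriangleleft T$. Hence $T\leq R$, and the claim is proved.

(i) The group $N$ is transitive and preserves the fixed-point set of $T$, so
this set is empty. Every point is therefore moved by one of the $r$ generators
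of $R$.

(ii) If $V$ is not homogeneous as an $N$-module, apply (i) to the set of its
homogeneous components. A vector fixed by $y$ is determined by one component
from each cycle of $y$, and the bound follows. If $V$ is homogeneous, the
$N$-submodule $\mathrm{C}_{V}(T)$ must be zero, since otherwise $T$ would act
trivially on $V$. So one of the $r$ generators of $R$ has a fixed space of
codimension at least $(\dim V)/r$.
\end{proof}

Put
\[
m=6r(2d+c+s+7).
\]
A \emph{string} is a tuple $\mathbf{u}=(u_{1},\ldots,u_{mr})$ in which $u_{i}$
is conjugate in $G$ to $y_{j}$ whenever $i\equiv j\pmod r$. Write
$\pi(\mathbf{u})=u_{1}\cdots u_{mr}$.

For the next two propositions, fix a quasi-minimal $N\leq K$ and a string
$\mathbf{u}$ with $G=N\langle\mathbf{u}\rangle$. Choose $a_{1},\ldots,a_{mr}\in N$
uniformly and independently at random, and let $\mathbf{u}^{\mathbf{a}}$ be
the string with entries $u_{i}^{a_{i}}$.

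\begin{proposition}
\label{gen}The probability that $\mathbf{u}^{\mathbf{a}}$ generates $G$
exceeds $3/4$.
\end{proposition}

\begin{proof}
By Lemma \ref{qm}(ii) we may factor out $Z$, so that $N$ is a non-central
minimal normal subgroup. If $\mathbf{u}^{\mathbf{a}}$ does not generate $G$,
its entries lie in a maximal subgroup $L$ with $NL=G$. Put $t=|G:L|$, and let
$\fp_{L}(g)$ be the proportion of the cosets of $L$ that are fixed by $g$. As
$N$ is transitive on these cosets, $\fp_{L}(g)$ is the probability that
$g^{a}\in L$ for random $a\in N$. We shall prove:

\begin{enumerate}
\item[(a)] for each such $L$, some $y\in Y$ has $\fp_{L}(y)\leq t^{-1/(6r)}$;

\item[(b)] for each $t$, there are at most $t^{2d+4+c}$ such $L$ of index $t$.
\end{enumerate}

\noindent A string contains $m$ conjugates of each $y\in Y$, so the
probability of failure is then at most
\[
\sum_{t\geq2}t^{2d+4+c-m/(6r)}\leq\sum_{t\geq2}t^{-3}<\frac{1}{4}.
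\]

Put $D=L\cap N$. As $L$ is maximal, $D$ is maximal among the proper
$L$-invariant subgroups of $N$. Note also that
\begin{equation}
L=D\langle x_{1}g_{1},\ldots,x_{d}g_{d}\rangle\quad\text{for some }x_{1},\ldots,x_{d}\in N.\label{L}
\end{equation}

\emph{Case 1.} Suppose that $N$ is abelian. Then $D=1$ and $t=|N|$, so
(\ref{L}) gives (b). As $N$ acts regularly on the cosets of $L$, an element $y$
fixes either none of them or $|\mathrm{C}_{N}(y)|$ of them. Now Lemma
\ref{fix}(ii) gives (a).

\emph{Case 2.} Suppose that $N=S_{1}\times\cdots\times S_{n}$ with the $S_{j}$
simple. Then $n\geq3$, and $L$ permutes the factors transitively. Let $D_{j}$
be the projection of $D$ to $S_{j}$. If the $D_{j}$ are proper subgroups, then
$D=\prod D_{j}$ by maximality; we call this \emph{product type}. Otherwise $D$
is a subdirect product of simple groups. It is then a direct product of full
diagonal subgroups, one for each part of some partition of $\{1,\ldots,n\}$;
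we call this \emph{diagonal type}. The partition is $G$-invariant and its
parts have a common size, at least $2$, so $t\geq|N|^{1/2}$.

To prove (a), we choose $y\in Y$ and $I\subseteq\{1,\ldots,n\}$ such that
\[
I\cap Iy=\varnothing,\qquad|I|\geq n/(6r),
\]
and such that, in diagonal type, $I\cup Iy$ contains no whole part. Take $y$
from Lemma \ref{fix}(i). Selecting alternate points in its non-trivial cycles
gives a set $I$ with $I\cap Iy=\varnothing$ and $|I|\geq n/(3r)$. This
suffices in product type. In diagonal type with only one part it suffices
unless $|I|=n/2$; in that event $|I|\geq2$, and we delete one point from $I$.
If there are several parts, make the same choice for the action of $G$ on the
set of parts, and let $I$ consist of all but one of the points of each
selected part.

Put $M=\prod_{j\in I}S_{j}$. Suppose that $y$ fixes two cosets $\omega$ and
$\omega b$ of $L$, where $b\in M$. Then $b^{y}b^{-1}$ lies in the stabilizer
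$N_{\omega}$, which is an $N$-conjugate of $D$. The elements $b^{y}$ and
$b^{-1}$ have disjoint supports, contained in $Iy$ and $I$. In product type it
follows that $b\in N_{\omega}$. In diagonal type the support of any element of
$N_{\omega}$ is a union of parts, so $b=1$. Thus $y$ fixes at most one point
in each $M$-orbit. These orbits have length $t^{|I|/n}$ in product type, and
length $|M|\geq t^{|I|/n}$ in diagonal type. This proves (a).

We turn to (b). If $D$ is of diagonal type, the elements $x_{i}g_{i}$ in
(\ref{L}) generate a group that is transitive on the simple factors of $D$. By
(B), they generate $L$ together with two further elements of $N$. So at most
$|N|^{d+2}\leq t^{2d+4}$ subgroups $L$ of index $t$ have $D$ trivial or of
diagonal type.

In the remaining case $1<D_{j}<S_{j}$ and $L=\mathrm{N}_{G}(D)$. Let $A$ and
$B$ be the groups of automorphisms of $S_{j}$ induced by
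$\mathrm{N}_{G}(S_{j})$ and $\mathrm{N}_{L}(S_{j})$ respectively. Then
$A=S_{j}B$ is almost simple and does not depend on $L$. If $E$ is
$B$-invariant and $D_{j}\leq E<S_{j}$, the product of the $L$-conjugates of
$E$ is a proper $L$-invariant subgroup of $N$ containing $D$, whence
$E=D_{j}$. Also $S_{j}\not\leq B$, because $B$ normalizes $D_{j}$. It follows
that $B\cap S_{j}=D_{j}$ and that $B$ is maximal in $A$, of index $t^{1/n}$.
By (E) there are at most $t^{c/n}$ possibilities for each $D_{j}$, and so at
most $t^{c}$ for $L$. As $t^{2d+4}+t^{c}\leq t^{2d+4+c}$, this proves (b).
\end{proof}

\section{Products of conjugates}

We keep $N$, $\mathbf{u}$ and $\mathbf{a}$ as above. The product
$\pi(\mathbf{u}^{\mathbf{a}})$ lies in the coset $N\pi(\mathbf{u})$, and we now
show that it is well spread over this coset.

\begin{proposition}
\label{equi}The product $\pi(\mathbf{u}^{\mathbf{a}})$ takes each value with
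probability at most $3/(2|N|)$.
\end{proposition}

\begin{proof}
Put $v_{i}=u_{i+1}\cdots u_{mr}$, $w_{i}=u_{i}^{v_{i}}$ and
$b_{i}=a_{i}^{v_{i}}$. Since $u^{a}=u[u,a]$, we have
\[
\pi(\mathbf{u}^{\mathbf{a}})=\pi(\mathbf{u})\,[w_{1},b_{1}]\cdots[w_{mr},b_{mr}].
\]
The $b_{i}$ are uniform and independent in $N$, and the $w_{i}$ form a string
that generates the same subgroup as $\mathbf{u}$.

For $\theta\in\Irr(N)$, let $\rho$ be a unitary representation affording
$\theta$. For $w\in G$ put
\[
F_{\theta}(w)=\frac{1}{|N|}\sum_{b\in N}\rho([w,b])
=\frac{1}{|N|}\sum_{b\in N}\rho(b^{w})^{-1}\rho(b).
\]
By Fourier inversion, the probability that $\prod_{i}[w_{i},b_{i}]$ equals a
given $x\in N$ is
\begin{equation}
\frac{1}{|N|}\sum_{\theta\in\Irr(N)}\theta(1)\,
\tr\bigl(\rho(x)^{-1}F_{\theta}(w_{1})\cdots F_{\theta}(w_{mr})\bigr).\label{four}
\end{equation}
Now $\rho(b^{w})F_{\theta}(w)=F_{\theta}(w)\rho(b)$ for all $b\in N$. By
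Schur's lemma, $F_{\theta}(w)=0$ unless $w$ fixes $\theta$. Since
$G=N\langle w_{1},\ldots,w_{mr}\rangle$, only the $G$-invariant characters
contribute to (\ref{four}).

Let $\theta$ be $G$-invariant, and choose a unitary operator $U$ with
$\rho(b^{w})=U^{-1}\rho(b)U$ for all $b\in N$. The average of the operators
$\rho(b)^{-1}U\rho(b)$ is the scalar $\tr(U)/\theta(1)$, so
$F_{\theta}(w)=(\tr(U)/\theta(1))\,U^{-1}$. Hence the operator norm
$\kappa_{\theta}(w)$ of $F_{\theta}(w)$ satisfies
\begin{equation}
\kappa_{\theta}(w)^{2}=\frac{|\tr U|^{2}}{\theta(1)^{2}}
=\frac{1}{|N|}\sum_{b\in N}\frac{\theta([w,b])}{\theta(1)},\label{kappa}
\end{equation}
where the second equality comes from taking the trace of $F_{\theta}(w)$. In
particular $\kappa_{\theta}$ is a class function on $G$, bounded by $1$. The
trivial character contributes $1/|N|$ to (\ref{four}). So it is enough to find
one $y\in Y$ such that
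\begin{equation}
\sum_{\theta}\theta(1)^{2}\kappa_{\theta}(y)^{m}\leq\frac{1}{2},\label{goal}
\end{equation}
where $\theta$ runs over the non-trivial $G$-invariant irreducible characters
of $N$.

\emph{Case 1.} Suppose that $V=N/Z$ is abelian, and choose $y$ by Lemma
\ref{fix}(ii). Each $\theta$ in (\ref{goal}) is non-linear, because $N=[N,G]$.
The elements that $\rho$ represents by scalars therefore form a proper
$G$-invariant subgroup of $N$, and this is $Z$ by Lemma \ref{qm}. If
$x\in N\setminus Z$, then $\rho([x,b])$ is a scalar other than $1$ for some
$b\in N$; since $x^{b}=x[x,b]$, this forces $\theta(x)=0$. It follows that
$\theta(1)^{2}=|V|$, and that $\theta$ is determined by a linear character of
$Z/[Z,G]$. It also follows from (\ref{kappa}) that
\[
\kappa_{\theta}(y)^{2}\leq|\mathrm{C}_{V}(y)|/|V|\leq|V|^{-1/(2r)}.
\]

We claim that $|Z:[Z,G]|\leq|V|^{d}$. To see this, factor out $[Z,G]$, so that
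$Z$ is central in $G$. Fix $x\in N\setminus Z$. The map $b\mapsto[x,b]$ induces
a homomorphism $V\rightarrow Z$; let $W$ be its image. The centre of $N/W$ is
$G$-invariant and contains the images of $x$ and $Z$, so $N/W$ is abelian. As
$N=[N,G]$, the group $N/W$ is the product of the $d$ subgroups $[N/W,g_{i}]$,
each of which is an image of $V$. Thus $|N|\leq|W||V|^{d}\leq|V|^{d+1}$, and
the claim follows.

The sum in (\ref{goal}) is therefore at most $|V|^{d+1-m/(4r)}\leq1/2$.

\emph{Case 2.} Suppose that $N$ is a central product of quasisimple groups
$Q_{1},\ldots,Q_{n}$, where $n\geq3$. Choose $y$ by applying Lemma
\ref{fix}(i) to the set of these factors. We may write
$\rho=\rho_{1}\otimes\cdots\otimes\rho_{n}$, where $\rho_{j}$ is an irreducible
unitary representation of $Q_{j}$ on a space $W_{j}$. As $\theta$ is
$G$-invariant, the characters of the $\rho_{j}$ are $G$-conjugate. So $\theta$
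is determined by the character $\phi\neq1$ of $\rho_{1}$, and
$\theta(1)=\phi(1)^{n}$.

Whenever $Q_{j}^{y}=Q_{k}$, there is a unitary map $W_{j}\rightarrow W_{k}$
that carries $\rho_{j}(b)$ to $\rho_{k}(b^{y})$ for all $b\in Q_{j}$. The
tensor product of these maps serves as $U^{-1}$ for $w=y$. Its trace is the
product, over the cycles of $y$, of the trace of the composite map around the
cycle. Each such composite is a unitary operator on a space of dimension
$\phi(1)$, and there are at most $n(1-1/(2r))$ cycles. By (\ref{kappa}),
\[
\kappa_{\theta}(y)\leq\phi(1)^{-n/(2r)}.
\]
Since $m/(2r)\geq s+2$, Lemma \ref{zeta} shows that the sum in (\ref{goal}) is
at most
\[
\sum_{1\neq\phi\in\Irr(Q_{1})}\phi(1)^{n(2-m/(2r))}\leq\frac{1}{2}.
\]
This establishes (\ref{goal}) in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conj}]
Put $z=(y_{1}\cdots y_{r})^{2m}$. We show by induction on $|K|$ that \emph{every
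$h\in Kz$ is equal to $\pi(\mathbf{u})\pi(\mathbf{v})$ for some strings
$\mathbf{u}$ and $\mathbf{v}$, each of which generates $G$.} It then follows
that each element $hz^{-1}$ of $K$ is a product of $4mr=O(dr^{2})$ conjugates
of the $y_{i}^{\pm1}$.

If $K=1$, let both strings consist of $(y_{1},\ldots,y_{r})$ repeated $m$
times. Otherwise choose a quasi-minimal $N\leq K$. The inductive hypothesis for
$G/N$ provides strings $\mathbf{u}$ and $\mathbf{v}$, each generating $G$
modulo $N$, with $h\in N\pi(\mathbf{u})\pi(\mathbf{v})$. Let
\[
A=\{\pi(\mathbf{u}^{\mathbf{a}})\mid a_{1},\ldots,a_{mr}\in N,\ \langle\mathbf{u}^{\mathbf{a}}\rangle=G\},
\]
and define $B$ in the same way from $\mathbf{v}$. Propositions \ref{gen} and
\ref{equi} give $3/4<|A|\cdot3/(2|N|)$, so $|A|>|N|/2$. Likewise $|B|>|N|/2$.
The subsets $A$ and $hB^{-1}$ of the coset $N\pi(\mathbf{u})$ must therefore
meet. Thus $h\in AB$, which completes the induction.
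\end{proof}

\section{Products of powers\label{powers}}

We now prove Theorem \ref{main}. Let $H$ be a $d$-generator group, and put
$G=H^{q}$ and $X=H_{q}$. The set $X$ generates $G$, contains $1$, and is closed
under inversion and conjugation. By (A) and Schreier's formula, $G$ can be
generated by $r=d\beta(d,q)$ elements.

`Bounded' will mean bounded in terms of $d$ and $q$. Say that a normal subgroup
$M$ of $G$ is \emph{reached} if $G=X^{\ast k}M$ with $k$ bounded. In that case,
lifting generators of $G/M$ gives
\begin{equation}
G=M\langle y_{1},\ldots,y_{r}\rangle\quad\text{with }y_{1},\ldots,y_{r}\in X^{\ast k}.\label{ys}
\end{equation}
If $M$ is reached and $M_{1}\leq M$ is normal in $G$, then each of the
following conditions ensures that $M_{1}$ is reached:

\begin{enumerate}
\item[(R1)] $M\subseteq X^{\ast l}M_{1}$ with $l$ bounded;

\item[(R2)] $|M:M_{1}|$ is bounded;

\item[(R3)] $M/M_{1}$ is acceptable in $G/M_{1}$.
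\end{enumerate}

\noindent The first is clear. For (R2), apply Lemma \ref{dense} to the image of
$X^{\ast k}$ in $G/M_{1}$. For (R3), Theorem \ref{conj} and (\ref{ys}) show
that (R1) holds. Starting from $G$, we shall reach the trivial subgroup by a
fixed number of such moves.

\medskip

\emph{The soluble quotient.} The subgroup $G^{\prime}G^{q}=G_{q}G^{\prime}$ has
index at most $q^{r}$, so $G^{\prime}$ is reached by (R2) and (R1). Take the
$y_{i}$ of (\ref{ys}) for $M=G^{\prime}$. They generate the largest nilpotent
quotient $G/\gamma_{\infty}(G)$, and $[G,y_{i}]\subseteq X^{\ast2k}$. So
$\gamma_{\infty}(G)$ is reached by Lemma \ref{nilp} and (R1). Let $P$ be the
last term of the derived series of $G$. Then $\gamma_{\infty}(G)/P$ is
acceptable in the soluble group $G/P$, so $P$ is reached by (R3).

\medskip

\emph{An acceptable subgroup.} Let $\mathcal{S}$ be the set of chief factors of
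$G$ of the form $S$ or $S\times S$ with $S$ simple, and put
\[
C=P\cap\bigcap_{M\in\mathcal{S}}\mathrm{C}_{G}(M),\qquad K=[C,P].
\]
As $P$ is perfect, the three subgroup lemma gives $K=[K,P]$, and so $K=[K,G]$.
Since $K$ centralizes every member of $\mathcal{S}$, none of them lies inside
$K$. Thus $K$ is acceptable. By (R3), it remains only to reach $K$.

\medskip

\emph{The section $P/K$.} For $M\in\mathcal{S}$ the group $\mathrm{Out}(M)$ is
soluble by (B), so $P$ induces exactly the inner automorphisms of $M$. Hence
$P/C$ is a direct product of simple groups, which $G$ permutes in orbits of
length at most $2$. Its perfect central extension $P/K$ is a central product of
corresponding quasisimple groups $Q$. Call $Q$ \emph{small} if
$Q/\mathrm{Z}(Q)$ has exponent dividing $q$, and let $E/K$ be the product of
the factors that are not small. Then $E\vartriangleleft G$.

By (A) and (B), a small factor $Q$ has $|Q/\mathrm{Z}(Q)|\leq\beta(2,q)$.
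Schur multipliers are finite, so $|Q|$ is bounded. Each orbit of small factors
gives a chief factor of $G$ of bounded order, whose centralizer has bounded
index in $G$. Different orbits give different centralizers, and the
$r$-generator group $G$ has only boundedly many subgroups of bounded index. So
$|P:E|$ is bounded, and $E$ is reached by (R2).

Finally, let $Q$ be a factor that is not small. By the formula of Frobenius,
the number of ways to write $x\in Q$ as a product of $s$ commutators is
\[
|Q|^{2s-1}\sum_{\phi\in\Irr(Q)}\phi(x)\phi(1)^{1-2s}.
\]
This is positive by Lemma \ref{zeta}, since $|\phi(x)|\leq\phi(1)$ and
$2s-2\geq s$. A commutator $[a,b]$ in $Q$ depends only on the coset
$b\mathrm{Z}(Q)$, so by (C) we may take $b\in Q_{q}^{\ast\mu}$. Then
$[a,b]=(b^{-1})^{a}b\in Q_{q}^{\ast2\mu}$. Hence $Q=Q_{q}^{\ast2s\mu}$. The
factors commute with one another, so $E\subseteq X^{\ast2s\mu}K$. Thus $K$ is
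reached by (R1), and Theorem \ref{main} is proved.

\end{document}
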